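\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\uu}{\mathbf{u}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\aut}{aut}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pair}{pair}
\allowdisplaybreaks

\title{Subgraph distributions in random regular graphs of arbitrary degree}
\author{Claude}
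\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every fixed graph $H$, we determine exactly which degrees $d=d(n)$ make the number of copies of $H$ in a uniformly random $d$-regular graph asymptotically Gaussian. Unless the count is deterministic, this happens if and only if $\min(d,n-d)\to\infty$ and $d$ is above the threshold for the appearance of $H$. Even for triangles, the range $\sqrt n\ll d\ll n/\log n$ was open. We also find the asymptotic variance, a polynomial rate of convergence, the sharp condition for joint normality of graph factors, and a central limit theorem for polynomial statistics of the spectrum. This extends the results of Sah and Sawhney from $\min(d,n-d)\ge n/\log n$ to the optimal range.

The proof uses no asymptotic enumeration. It rests on a switching recursion for the Fourier coefficients of the random graph, which turns a crude initial bound into a sharp one at all degrees simultaneously.
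\end{abstract}

\maketitle

\section{Introduction}
Fix a graph $H$, let $X_H$ count its copies in a random graph on $n$ vertices, and put
\[m(H)=\max\{e(F)/v(F)\colon F\subseteq H,\ v(F)\ge1\}.\]
In the binomial model $\G(n,p)$, Ruci\'nski \cite{Ru88} proved that $X_H$ is asymptotically normal exactly when $np^{m(H)}\to\infty$ and $n^2(1-p)\to\infty$. Barbour, Karo\'nski, and Ruci\'nski \cite{BKR89} supplied a rate of convergence, and Janson \cite{Jan94} described the joint fluctuations of such counts in terms of graph factors.

For the uniformly random $d$-regular graph $\G(n,d)$, results have been confined to the two ends of the range of $d$. For fixed $d$, short cycle counts are asymptotically Poisson, by Bollob\'as \cite{Bol80} and Wormald \cite{Wor81}. Kim, Sudakov, and Vu \cite{KSV07} studied the threshold for the appearance of $H$. Normality for slowly growing $d$ was proved for cycles by McKay, Wormald, and Wysocka \cite{MWW04}, and for strictly balanced graphs by Gao and Wormald \cite{GW08}. For triangles, Gao \cite{Gao24} extended normality to $d=O(n^{1/2})$ and found the variance for $d=o(n^{2/5})$.

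At the other end, Sah and Sawhney \cite{SS23} answered a question of McKay \cite{McK10} by proving that $X_H$ is asymptotically normal for connected non-star $H$ when $\min(d,n-d)\ge n/\log n$. They derived this from a joint central limit theorem for graph factors, and they proposed extending it to all densities. To our knowledge the intermediate range has remained open even for triangles; see the recent account in \cite{DG26}. We settle the problem for all $H$ and all $d$.

\begin{definition}
Throughout, $1\le d\le n-2$, $dn$ is even, and $G\sim\G(n,d)$. We set
\[p=\frac d{n-1},\qquad q=1-p,\qquad D=npq.\]
Thus $D$ is within a factor of $2$ of $\min(d,n-1-d)$. A \emph{core} is a graph with at least one vertex and minimum degree at least $2$.
\end{definition}

Let $N(H,F)$ be the number of subgraphs of $H$ isomorphic to $F$, and let $P_k$ and $C_k$ be the path and cycle on $k$ vertices. Define
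\begin{gather*}
\mu_H=\frac{n^{v(H)}p^{e(H)}}{\aut(H)},\qquad \psi(F)=\frac{(q/p)^{e(F)}}{n^{v(F)}},\qquad \Phi_H=\min_{F\subseteq H,\ v(F)\ge1}n^{v(F)}p^{e(F)},\\
\kappa_H=N(H,C_3)-\frac{N(H,P_4)}{n}+\frac{2N(H,P_3\sqcup K_2)}{n^2}-\frac{8N(H,3K_2)}{n^3}.
\end{gather*}
In a regular graph the numbers of stars and of pairs of disjoint edges are determined by $n$ and $d$. These are the only graphs that we need to exclude.

\begin{theorem}\label{thm:counts}
Fix a nonempty graph $H$ without isolated vertices which is neither a star nor $2K_2$. Let $d=d(n)$ and $\widehat X_H=(X_H-\E X_H)/\sqrt{\Var X_H}$.
\begin{enumerate}
\item We have $\widehat X_H\xrightarrow{d.}\N(0,1)$ if and only if $\min(d,n-d)\to\infty$ and $np^{m(H)}\to\infty$.
\item Uniformly in $d$, we have $\Var X_H=(1+O(D^{-1/2}))\mu_H^2\Lambda_H$, where
\[\Lambda_H=6\kappa_H^2\psi(C_3)+\sum_{F}N(H,F)^2\aut(F)\psi(F)\]
and the sum is over isomorphism classes of cores other than $C_3$.
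\item If $\Var X_H>0$, then the Wasserstein distance between $\widehat X_H$ and $\N(0,1)$ is $O(D^{-1/2}+\Phi_H^{-1/2})$.
\end{enumerate}
\end{theorem}

\begin{remark}
For forests and cycles the criterion is just $\min(d,n-d)\to\infty$. For dense graphs, (2) reduces to the three variance formulas of \cite{SS23}. At lower densities other terms take over. For example, if $1\ll d\le n/2$ then $\Var X_{C_\ell}\asymp d^\ell+d^{2\ell-3}/n^2$, so for $\ell\ge6$ the source of the fluctuations changes at $d=n^{2/(\ell-3)}$.

The bound in (3) is sharp for $H=K_4$ when $1\ll n^4p^6\le D$, because $X_H$ is then an integer with variance of order $\Phi_H$. We do not claim that the term $D^{-1/2}$ is optimal.
\end{remark}

We next turn to graph factors. Let $x_e$ be the indicator that $e\in G$, let $\chi_e=(x_e-p)/\sqrt{pq}$, and let $\chi_S=\prod_{e\in S}\chi_e$.

\begin{definition}
For a connected core $H$, the \emph{graph factor} $\gamma_H$ is the sum of $\chi_S$ over all copies $S$ of $H$ in $K_n$. Put $\sigma_H^2=n^{v(H)}/\aut(H)$. Let $E_H=(-1)^{\ell/2}n^{\ell/2}/\ell$ if $H=C_\ell$ with $\ell$ even, and let $E_H=0$ otherwise. Set $\widetilde\gamma_H=(\gamma_H-E_H)/\sigma_H$.
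\end{definition}

\begin{theorem}\label{thm:main}
Fix a finite collection $\mathcal H$ of pairwise nonisomorphic connected cores, and let $d=d(n)$. Then
\[(\widetilde\gamma_H)_{H\in\mathcal H}\xrightarrow{d.}\N(0,1)^{\otimes\mathcal H}\]
if and only if $n(pq)^{m(H)}\to\infty$ for every $H\in\mathcal H$. Moreover, uniformly in $d$, we have $\Var\gamma_H=(1+O(D^{-1/2}))\sigma_H^2$ and $\E\gamma_H=E_H+O(D^{-1/2}\sigma_H)$.
\end{theorem}

\begin{remark}
The main theorem of \cite{SS23} is the case $\min(d,n-d)\ge n/\log n$, with error $n^{-1/6}$ in place of $D^{-1/2}$. The sign $(-1)^{\ell/2}$ is absent from $E_H$ in the arXiv version of that paper. It corresponds to a factor $i^{|S|}$ in their contour integral, and it does not affect their results on counts or traces.
\end{remark}

Finally, we obtain the global fluctuations of the spectrum of the adjacency matrix $A_G$. Gaussian limits were known for slowly growing $d$ by Johnson \cite{Joh15} (see \cite{DJPP13} for the permutation model), and for dense graphs by \cite{SS23}.

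\begin{corollary}\label{cor:trace}
Fix a real polynomial $f$ and write $f(2\cos t)=\hat f_0+2\sum_{\ell\ge1}\hat f_\ell\cos\ell t$. If $\min(d,n-d)\to\infty$, then
\[\tr f(A_G/\sqrt D)-\E\tr f(A_G/\sqrt D)\xrightarrow{d.}\N\Big(0,\sum_{\ell\ge3}2\ell\hat f_\ell^2\Big).\]
\end{corollary}

\subsection{Proof techniques}
The overall plan follows \cite{SS23}: estimate $\E\chi_S$, compute moments of graph factors by overlaying copies, and use regularity to eliminate vertices of degree $1$. The restriction on $d$ there comes from the first step, which uses the contour integrals of McKay and Wormald \cite{MW90}. Our main new ingredient is Proposition~\ref{prop:fourier}, which evaluates $n^{|S|/2}\E\chi_S$ up to $O(D^{-1/2})$ for every $d$. Upper bounds on such expectations, for edge sets of growing size and $\log^{10}n\ll d\le cn$, were obtained in a different way by Sarid \cite{Sar22}.

A single switching expresses $\E\chi_S$ through coefficients of smaller graphs and of graphs with up to two more edges. Identities of this type underlie the spectral results of Bauerschmidt, Huang, Knowles, and Yau \cite{BHKY20} and He \cite{He22}. Since larger graphs appear, one cannot induct on $|S|$. The key point is that the problematic larger graphs also have a larger matching number $\nu$. As a result the recursion improves the crude bound $|\E\chi_S|\lesssim n^{-\nu(S)/6}$ by a power of $n$ each time it is applied, until the true order is reached. The crude bound comes from comparison with $\G(n,p)$, in the spirit of \cite{KSVW01}. The same switching identity, combined with Stein's method, gives the rate of convergence. Switchings and Stein's method were combined for Poisson approximation in \cite{Joh15}.

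\subsection{Organization}
Section~\ref{sec:switch} estimates $\E\chi_S$. Section~\ref{sec:moments} proves the normality and moment statements of Theorem~\ref{thm:main}. Section~\ref{sec:factors} treats graphs with leaves and proves the converse. Section~\ref{sec:deduce} deduces Theorem~\ref{thm:counts}(1), (2) and Corollary~\ref{cor:trace}. Section~\ref{sec:rate} proves Theorem~\ref{thm:counts}(3).

\subsection{Notation}
We write $f\lesssim g$ for $f=O(g)$. All estimates hold for large $n$, with constants that depend on the sizes of the fixed graphs involved but not on $d$. We write $V(S)$ for the set of vertices covered by an edge set $S$, $(n)_k$ for the falling factorial, and $x_+$ for $\max(x,0)$. Put
\[\alpha=\sqrt{q/p},\qquad\theta=\alpha-\alpha^{-1}=\frac{q-p}{\sqrt{pq}},\qquad\tau=\theta n^{-1/2}.\]
Then $|\tau|\le D^{-1/2}\le\sqrt2$ and $|\chi_e|\le(pq)^{-1/2}$. We will constantly use the identities
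\begin{equation}\label{eq:basic}
x_e=p(1+\alpha\chi_e),\qquad 1-x_e=q(1-\alpha^{-1}\chi_e),\qquad\chi_e^2=1+\theta\chi_e,\qquad\sum_{w\ne u}\chi_{uw}=0.
\end{equation}
Taking the complement of $G$ exchanges $p$ and $q$ and negates every $\chi_e$.

\section{Cancellation Estimates Based on Switchings}\label{sec:switch}
\subsection{Preliminary estimates}
The first two lemmas are standard, and we include their short proofs.

\begin{lemma}\label{lem:upper}
For an edge set $S$ of bounded size, $\Prob[S\subseteq G]\lesssim p^{|S|}$ and $\E|\chi_S|\lesssim(pq)^{|S|/2}$.
\end{lemma}
\begin{proof}
For the first bound we may assume $p\le1/10$. Fix $ab\in S$. If $G\supseteq S$, there are at least $nd-4|S|d-2d^2\ge nd/2$ ordered pairs $(c,c')$ outside $V(S)$ with $cc'\in G$ and $bc,c'a\notin G$. Replacing $ab,cc'$ by $bc,c'a$ gives a $d$-regular graph containing $S-ab$, and each such graph arises at most $d^2$ times. Hence $\Prob[S\subseteq G]\le2p\,\Prob[S-ab\subseteq G]$, and we induct. For the second bound, assume $p\le1/2$ by complementation and expand $\prod_{e\in S}(x_e+p)/\sqrt{pq}\ge|\chi_S|$.
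\end{proof}

\begin{lemma}\label{lem:regular}
The binomial graph $\G(n,p)$ is $d$-regular with probability at least $n^{-n-2}$.
\end{lemma}
\begin{proof}
The number of edges has mode $p\binom n2=nd/2$, so it takes this value with probability at least $n^{-2}$. There are at most $n^n$ degree sequences. It therefore suffices to show that the constant sequence has the most realizations among sequences with sum $nd$.

Suppose $d_1\ge d_2+2$. Fix the status of the pair $12$ and of all pairs avoiding $\{1,2\}$. This determines how many neighbors each other vertex must have in $\{1,2\}$. If $s$ vertices need exactly one, then the number of completions, when nonzero, is $\binom s{(s+d_1-d_2)/2}$. This does not decrease when $(d_1,d_2)$ is replaced by $(d_1-1,d_2+1)$. Repeating such moves leads to the constant sequence.
\end{proof}

Let $\nu(S)$ be the size of a largest matching in $S$.

\begin{lemma}\label{lem:crude}
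For an edge set $S$ of bounded size, $|\E\chi_S|\lesssim n^{-\nu(S)/6}$.
\end{lemma}
\begin{proof}
Write $\nu=\nu(S)$ and assume $\nu\ge1$. Label $V(S)$ as $[v]$ so that $\{2i-1,2i\}\in S$ for $i\le\nu$. Choose disjoint sets $V_1,\dots,V_v\subseteq[n]$ of size $h=\lfloor n/v\rfloor$, and put
\[Z=h^{-v}\sum_{u_1\in V_1,\dots,u_v\in V_v}\ \prod_{ij\in S}\chi_{u_iu_j}.\]
By symmetry, $\E Z=\E\chi_S$.

Let $r=2\lceil n\log n\rceil$. Then $Z^r$ is an average, over $r$ independent uniform tuples $(u_1,\dots,u_v)$, of products of size at most $(pq)^{-r|S|/2}$. In $\G(n,p)$ such a product has mean zero unless, for each $i\le\nu$, the $r$ chosen pairs $(u_{2i-1},u_{2i})$ take at most $r/2$ distinct values. These $\nu$ events are independent, and each has probability at most $\binom{h^2}{r/2}(r/2h^2)^r\le(2r/h^2)^{r/2}$. Conditioning $\G(n,p)$ to be $d$-regular gives $\G(n,d)$, so Lemma~\ref{lem:regular} yields
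\[|\E\chi_S|\le(\E Z^r)^{1/r}\le n^{(n+2)/r}(pq)^{-|S|/2}(2r/h^2)^{\nu/2}\lesssim(pq)^{-|S|/2}n^{-\nu/3}.\]
Take the geometric mean of this bound and the second bound of Lemma~\ref{lem:upper}.
\end{proof}

\subsection{Graph factor estimates}
Put $\xi(S)=n^{|S|/2}\E\chi_S$, which depends only on the isomorphism type of $S$. Let $\pair(S)$ be the number of partitions of $S$ into pairs of edges that share a vertex. Thus $\pair(\emptyset)=1$, and $\pair(S)=0$ if $|S|$ is odd.

\begin{proposition}\label{prop:fourier}
For an edge set $S$ of bounded size, uniformly in $1\le d\le n-2$,
\[\xi(S)=(-1)^{\lfloor|S|/2\rfloor}\pair(S)+O(D^{-1/2}).\]
In particular $|\E\chi_S|\lesssim n^{-|S|/2}$.
\end{proposition}
\begin{proof}
\textbf{Step 1: Removing a leaf.}
Let $T$ be an edge set, $u$ a vertex, $V=V(T)\cup\{u\}$, and $w\notin V$. All choices of $w$ are equivalent, so the last identity in \eqref{eq:basic} gives
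\[(n-|V|)\,\E\chi_T\chi_{uw}=-\sum_{z\in V\setminus\{u\}}\E\chi_T\chi_{uz}.\]
If $uz\in T$, then $\chi_T\chi_{uz}=\chi_{T-uz}+\theta\chi_T$. Multiplying by $n^{(|T|-1)/2}$, we obtain
\begin{equation}\label{eq:leaf}
\xi(T+uw)=-\sum_{e\in T\colon u\in e}\big(\xi(T-e)+\tau\xi(T)\big)+O\Big(n^{-1}\max_{|S'\setminus T|\le1}|\xi(S')|\Big).
\end{equation}

\textbf{Step 2: Removing an arbitrary edge.}
For a tuple $\uu=(a,b,c,c')$ of distinct vertices, let $e_1=ab$, $e_2=bc$, $e_3=cc'$, $e_4=c'a$. Abbreviate $x_i=x_{e_i}$ and $\chi_i=\chi_{e_i}$, and set
\[Q_\uu=(pq)^{-2}x_1x_3(1-x_2)(1-x_4),\qquad Q'_\uu=(pq)^{-2}x_2x_4(1-x_1)(1-x_3).\]
Expanding by \eqref{eq:basic} and using $\alpha+\alpha^{-1}=(pq)^{-1/2}$ gives
\begin{equation}\label{eq:switch}
\sqrt{pq}\,(Q_\uu-Q'_\uu)=\chi_1+\chi_3-\chi_2-\chi_4+\theta(\chi_1\chi_3-\chi_2\chi_4)-\chi_1\chi_3(\chi_2+\chi_4)+\chi_2\chi_4(\chi_1+\chi_3).
\end{equation}
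Replacing $e_1,e_3$ by $e_2,e_4$ is a bijection from the $d$-regular graphs with $Q_\uu\ne0$ to those with $Q'_\uu\ne0$. Hence \eqref{eq:switch} is orthogonal to every function of the remaining edges.

Now let $ab\in S$ and $T=S-ab$, and choose $c,c'\notin V(S)$. Write $S_I=T\cup\{e_i\colon i\in I\}$, so that $S_1=S$. Let $\mathcal S$ consist of all edge sets $S'$ with $|S'\setminus T|\le2$, together with the four sets $S_I$ with $|I|=3$. Put
\[A=\max_{S'\subseteq T}|\xi(S')|,\qquad B=\max_{S'\in\mathcal S}|\xi(S')|.\]
Orthogonality of \eqref{eq:switch} to $\chi_T$ says that
\[\xi(S)=\xi(S_2)+\xi(S_4)-\xi(S_3)+\tau\big(\xi(S_{24})-\xi(S_{13})\big)+O(B/n).\]
Each of the five graphs on the right has a leaf, so we may apply \eqref{eq:leaf}. The edge $e_3$ is isolated in $S_3$ and $S_{13}$, so both contribute $O(B/n)$. Removing $e_2$ and then $e_4$ shows that $\xi(S_{24})=O(A+B/n)$. Finally, $S_2$ and $S_4$ produce sums over the edges of $T$ at $b$ and at $a$ respectively. Therefore
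\begin{equation}\label{eq:recursion}
\xi(S)=-\sum_{e\in T\colon e\cap\{a,b\}\ne\emptyset}\xi(T-e)+O(D^{-1/2}A+B/n).
\end{equation}

\textbf{Step 3: Boundedness.}
Let $\beta(S)=|S|/2-\nu(S)/6$. We show by induction on $j\ge0$ that, for edge sets of every fixed size,
\begin{equation}\label{eq:bootstrap}
|\xi(S)|\lesssim1+n^{\beta(S)-j/6},
\end{equation}
with a constant depending on $j$ and $|S|$. The case $j=0$ is Lemma~\ref{lem:crude}, and the case $S=\emptyset$ is trivial.

Assume \eqref{eq:bootstrap} for $j$. Apply \eqref{eq:recursion} with $ab$ chosen from a maximum matching of $S$. Adding an edge to any graph raises $\beta$ by $1/3$ or $1/2$. Hence $\beta(S')\le\beta(S)-1/3$ if $S'\subseteq T$, and $\beta(S')\le\beta(S)+2/3$ if $|S'\setminus T|\le2$. If $|I|=3$, then $S_I$ contains two disjoint edges covering $a,b,c,c'$, and these can replace $ab$ in the matching. So $\nu(S_I)\ge\nu(S)+1$ and $\beta(S_I)\le\beta(S)+5/6$. All of these graphs have at most $|S|+2$ edges, and so
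\[|\xi(S)|\lesssim A+B/n\lesssim1+n^{\beta(S)-j/6}(n^{-1/3}+n^{-1/6}).\]
This proves \eqref{eq:bootstrap} for $j+1$. Taking $j=3|S|$ gives $\xi(S)=O(1)$.

\textbf{Step 4: The main term.}
By Step 3, the error in \eqref{eq:recursion} is $O(D^{-1/2})$. Classifying pairings by the partner of $ab$ gives $\pair(S)=\sum_e\pair(T-e)$, over the same edges $e$ as in \eqref{eq:recursion}. The proposition follows by induction on $|S|$.
\end{proof}

\section{Deduction of Normality for Graph Factors}\label{sec:moments}
For any graph $F$, possibly with isolated vertices, define
\[\Gamma_F=\sum_{\phi\colon V(F)\hookrightarrow[n]}\chi_{\phi(F)},\qquad Y_F=n^{-v(F)/2}\Gamma_F,\qquad\lambda(F)=n^{v(F)}(pq)^{e(F)}.\]
Let $\bar y_F=2(-1)^{\ell/2}$ if $F=C_\ell$ with $\ell$ even, and $\bar y_F=0$ otherwise. For a connected core we have $\Gamma_F=\aut(F)\gamma_F$, and so $\widetilde\gamma_F=(Y_F-\bar y_F)/\sqrt{\aut(F)}$. If $S$ is a vertex-disjoint union of cycles $C$, then Proposition~\ref{prop:fourier} gives
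\begin{equation}\label{eq:cycles}
\xi(S)=\prod_C\bar y_C+O(D^{-1/2}).
\end{equation}

Let $a_k=\E\chi_e^k$. Since $\chi_e$ takes two values and has mean $0$ and variance $1$, we have $\chi_e^k=a_k+a_{k+1}\chi_e$. For $k\ge2$,
\[a_k=(pq)^{-(k-2)/2}\tilde a_k,\qquad\tilde a_k=q^{k-1}+(-1)^kp^{k-1}\in[-1,1],\qquad\tilde a_2=1.\]
Consider a multigraph with edge multiplicities $k_e\ge1$, and let $S$ be its set of edges with $k_e=1$. Expand every higher power and apply Proposition~\ref{prop:fourier}. Each multiple edge that is retained contributes a factor $|a_{k_e+1}|n^{-1/2}\le(pq)^{-(k_e-2)/2}D^{-1/2}$. Therefore
\begin{equation}\label{eq:multi}
\E\prod_e\chi_e^{k_e}=n^{-|S|/2}(pq)^{-\sum_e(k_e-2)_+/2}\Big(\xi(S)\prod_{k_e\ge2}\tilde a_{k_e}+O(D^{-1/2})\Big).
\end{equation}

An \emph{overlay} of cores $F_1,\dots,F_r$ is a partition of the disjoint union of their vertex sets in which no class has two vertices from the same $F_i$. Identifying each class to a point gives a multigraph $M$. Let $k_v$ and $k_e$ count the $F_i$ that contain a given vertex or edge of $M$. Call the vertex or edge \emph{single} if this count is $1$. Let $s_0$ and $s_1$ be the numbers of single vertices and single edges. The next lemma is a form of the overlay inequality of \cite{SS23}.

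\begin{lemma}\label{lem:overlay}
We have $s_1\ge s_0$. If equality holds, then the single vertices and edges form a union of components of $M$, each of which is a cycle and a component of one $F_i$. If in addition $k_v\le2$ for all $v$, then every other component of $M$ arises by identifying components of two of the $F_i$ along an isomorphism.
\end{lemma}
\begin{proof}
Each single vertex lies on at least two edges, all of them single. Hence $2s_1\ge2s_0$. Equality forces every single vertex to have degree $2$ and every single edge to have two single ends, which gives the second claim. In the last case, suppose that $v$ lies in exactly $F_i$ and $F_j$. No edge at $v$ is single, so each lies in both graphs. The neighbors of $v$ therefore lie in exactly $F_i$ and $F_j$, and this propagates through the component.
\end{proof}

Call an overlay \emph{tight} if $s_1=s_0$ and $k_v\le2$ for all $v$. Let $J_i\subseteq F_i$ consist of the vertices and edges that already occur in at least two of $F_1,\dots,F_{i-1}$. Then
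\[\sum_iv(J_i)=\sum_v(k_v-2)_+,\qquad\sum_ie(J_i)=\sum_e(k_e-2)_+,\qquad 2v(M)=\sum_iv(F_i)+s_0-\sum_iv(J_i).\]
Each overlay has $(n)_{v(M)}$ embeddings in $K_n$. Writing $S_M$ for its set of single edges, \eqref{eq:multi} gives
\begin{equation}\label{eq:moment}
\E\prod_{i=1}^rY_{F_i}=\sum_Mn^{-(s_1-s_0)/2}\prod_{i=1}^r\lambda(J_i)^{-1/2}\Big(\xi(S_M)\prod_{k_e\ge2}\tilde a_{k_e}+O(D^{-1/2})\Big).
\end{equation}
Here $\lambda(J_i)=1$ if $J_i$ has no vertices.

Call a core \emph{basic} if it is a cycle or has no component that is a cycle. Every connected core is basic.

\begin{lemma}\label{lem:second}
Every core $F$ satisfies $\E Y_F^2\lesssim1$. If $F$ and $F'$ are basic cores, then
\[\E Y_F=\bar y_F+O(D^{-1/2}),\qquad\Cov(Y_F,Y_{F'})=\aut(F)\mathbf 1_{F\simeq F'}+O(D^{-1/2}).\]
\end{lemma}
\begin{proof}
Apply \eqref{eq:moment} with $r\le2$, where no $J_i$ has a vertex. Every overlay contributes $O(1)$, and those that are not tight contribute $O(n^{-1/2})$. For one basic core, the unique overlay is tight only if the core is a cycle. For two basic cores, a tight overlay is either an isomorphism between them or a disjoint union of two cycles. Now use \eqref{eq:cycles}.
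\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, except for necessity]
The mean and variance are given by Lemma~\ref{lem:second}. Suppose that $n(pq)^{m(H)}\to\infty$ for every $H\in\mathcal H$. Since $m(H)\ge1$, we have $D\to\infty$. Also $\lambda(J)\ge(n(pq)^{m(H)})^{v(J)}\to\infty$ for every $J\subseteq H$ with a vertex.

Take $F_1,\dots,F_r\in\mathcal H$, with repetition allowed. Only tight overlays survive in \eqref{eq:moment}. By Lemma~\ref{lem:overlay}, a tight overlay is specified by a partial matching of $[r]$ and an isomorphism for each matched pair, and every unmatched graph must be a cycle. By \eqref{eq:cycles},
\[\E\prod_{i=1}^rY_{F_i}\to\sum_{\text{partial matchings}}\ \prod_{\{i,j\}\text{ matched}}\aut(F_i)\mathbf 1_{F_i=F_j}\prod_{i\text{ unmatched}}\bar y_{F_i}.\]
By Wick's formula, these are the mixed moments of independent variables $\N(\bar y_H,\aut(H))$. The method of moments completes the proof.
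\end{proof}

\section{Computations with Graph Factors}\label{sec:factors}
Let $S$ be a graph with a leaf $w$ whose neighbor is $u$, and let $T=S-w$. Summing over the image of $w$ and using \eqref{eq:basic} gives
\begin{equation}\label{eq:reduce}
\Gamma_S=-\sum_{z\colon uz\notin T}\Gamma_{T+uz}-\sum_{z\colon uz\in T}(\Gamma_{T-uz}+\theta\Gamma_T).
\end{equation}
Here $z$ ranges over $V(T)\setminus\{u\}$, and all graphs on the right have vertex set $V(T)$. This reduction is from \cite{SS23}. We need to track its effect precisely.

Let $t(S)$ be the number of components of $S$ that are trees, including isolated vertices. Let $j(S)$ be the least $j\in\{0,1,2,3\}$ such that $S$ contains the $j$th graph in the list
\[C_3,\qquad P_4,\qquad P_3\sqcup K_2,\qquad3K_2,\]
and let $j(S)=\infty$ if $S$ contains none of them. The $j$th graph has $j+3$ vertices. The only three-edge graph without isolated vertices that is missing from the list is $K_{1,3}$. It follows that $j(H)<\infty$ for every $H$ in Theorem~\ref{thm:counts}.

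\begin{lemma}\label{lem:general}
Every graph $S$ satisfies $\E Y_S^2\lesssim n^{t(S)}$. If $S$ is a forest, then $\Var Y_S\lesssim n^{t(S)-2j(S)}$. In particular, a forest has $\Var Y_S\lesssim n^{t(S)-2}$, and $Y_S$ is constant if also $j(S)=\infty$.
\end{lemma}
\begin{proof}
We induct on $v(S)$. The graph with no vertices is trivial, and cores are covered by Lemma~\ref{lem:second}. If $w$ is an isolated vertex, then $Y_S=(n-v(S)+1)n^{-1/2}Y_{S-w}$ and $t(S-w)=t(S)-1$, so both bounds follow. Otherwise $S$ has a leaf, and \eqref{eq:reduce} expresses $Y_S$ as a signed sum of terms
\[n^{-1/2}Y_{T+uz},\qquad n^{-1/2}Y_{T-uz},\qquad\tau Y_T.\]
We have $t(T)=t(S)$, $t(T+uz)\le t(S)$, and $t(T-uz)\le t(S)+1$. This proves the first bound.

Let $S$ be a forest. Then $T$ and $T-uz$ are forests whose values of $j$ are at least $j(S)$, so their terms obey the second bound. Also $t(T+uz)=t(S)-1$. If $T+uz$ has a cycle, then $S$ contains $P_4$. In this case $j(S)=1$, and the first bound gives variance $O(n^{t(S)-2})$, as required.

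If $T+uz$ is a forest, it suffices to show that $j(S)\le j(T+uz)+1$. Take a listed graph in $T+uz$, and if it uses $uz$, replace that edge by $uw$. The result is a three-edge subgraph of $S$ with at most one more vertex. It is not $K_{1,3}$, since otherwise the original three edges would all contain $u$. Hence it is also on the list.
\end{proof}

For bounded degree we use the theorem of Bollob\'as \cite{Bol80} and Wormald \cite{Wor81}: for fixed $d\ge2$ and $L$, the probability that $\G(n,d)$ has no cycle of length at most $L$ tends to $\exp(-\sum_{\ell=3}^L(d-1)^\ell/2\ell)>0$.

\begin{lemma}\label{lem:atom}
If $L$ and $\min(d,n-d)$ are bounded, then there is an event of probability $\Omega(1)$ on which every $\Gamma_F$ and $X_F$ with $v(F)\le L$ is constant.
\end{lemma}
\begin{proof}
Each $X_F$ is a linear combination of the $\Gamma_{F'}$ with $v(F')\le v(F)$, and conversely. By complementation we may therefore assume that $d$ is bounded. Take the event that $G$ has no cycle of length at most $L$, which is certain if $d=1$.

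We show by induction on $v(F)\le L$ that the number $\inj(F)$ of embeddings of $F$ in $G$ is constant on this event. It is zero if $F$ has a cycle. An isolated vertex contributes a factor $n-v(F)+1$. If $w$ is a leaf with neighbor $u$ and $T=F-w$, then
\[\inj(F)=d\inj(T)-\sum_{z\in V(T)\setminus\{u\}}\inj(T\cup\{uz\}).\qedhere\]
\end{proof}

Random variables with atoms of mass $\Omega(1)$ cannot converge to a continuous law under any normalization.

\begin{proof}[Proof of necessity in Theorem~\ref{thm:main}]
Let $H$ be a connected core, and suppose that $n(pq)^{m(H)}$ is bounded along a subsequence. We show that $\widetilde\gamma_H$ does not converge to $\N(0,1)$. By complementation, Lemma~\ref{lem:atom}, and passing to further subsequences, we may assume that $p\le1/2$, that $D\to\infty$, and that $\lambda(J)$ converges in $[0,\infty]$ for every $J\subseteq H$. It follows that $p\to0$ and that $H$ is not a cycle.

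Suppose first that $\lambda(J)\to0$ for some $J\subseteq H$, and take $J$ minimal. By Lemma~\ref{lem:upper}, with probability $1-o(1)$ there is no copy of $J$ in $G$. In that case $\prod_{e\in J}(\chi_{\phi(e)}+\alpha^{-1})=0$ for every injection $\phi$, and hence
\[Y_H=-\sum_{\emptyset\ne R\subseteq E(J)}\alpha^{-|R|}Y_{H-R},\]
where $H-R$ keeps all vertices of $H$. By Lemma~\ref{lem:general}, the term for $R$ has second moment $O(p^{|R|}n^t)$, where $t=t(H-R)$. This tends to zero if $t=0$.

If $t\ge1$, let $I$ be the set of vertices of $J$ lying in tree components of $H-R$. Every tree component meets $I$, because vertices outside $J$ still have degree at least $2$. So at most $|I|-t$ edges of $J$ outside $R$ meet $I$, and
\[\frac{\lambda(J)}{\lambda(J-I)}\ge n^{|I|}(pq)^{|R|+|I|-t}\gtrsim n^tp^{|R|}.\]
The left side tends to zero by minimality of $J$. Thus $Y_H\to0$ in probability.

Now suppose that $\lambda(J)\gtrsim1$ for all $J\subseteq H$. By \eqref{eq:moment}, all moments of $Y_H$ are bounded, so normality would force $\E Y_H^4\to3\aut(H)^2$. In \eqref{eq:moment} with $r=4$, overlays with $s_1>s_0$ contribute $o(1)$. The others have $s_1=0$ by Lemma~\ref{lem:overlay}. Their contributions are positive for large $n$, since $\tilde a_k\to1$. The tight overlays already contribute $3\aut(H)^2+o(1)$.

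Let $J\subseteq H$ have density $m(H)$. Then $J$ is induced and $\lambda(J)\lesssim1$. Identify copies $1$ and $2$ of $H$, identify copies $3$ and $4$, and glue the two results along $J$. This overlay is not tight, and it contributes $(1+o(1))/\lambda(J)\gtrsim1$. This is a contradiction.
\end{proof}

\section{Deduction of Subgraph Count and Trace Normality}\label{sec:deduce}
\begin{proof}[Proof of Theorem~\ref{thm:counts}(2)]
Expanding each $x_e$ by \eqref{eq:basic} gives
\begin{equation}\label{eq:expand}
\frac{X_H}{\mu_H}=\frac{(n)_{v(H)}}{n^{v(H)}}\sum_SN(H,S)U_S,\qquad U_S=\frac{\alpha^{e(S)}\Gamma_S}{(n)_{v(S)}}=(1+O(n^{-1}))\psi(S)^{1/2}Y_S.
\end{equation}
The sum is over isomorphism classes of graphs without isolated vertices, and the factors $1+O(n^{-1})$ are deterministic. Put $\eta=q/(np)\le1/D$, so that $\psi(C_\ell)=\eta^\ell$. Since $|\kappa_H|\asymp n^{-j(H)}$, we have
\[n^{-2j(H)}\eta^3\lesssim\Lambda_H,\qquad\psi(F)\lesssim\Lambda_H\quad\text{for every core }F\subseteq H.\]

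Graphs with at most two edges, and $K_{1,3}$, give constants by Lemma~\ref{lem:general}. Writing $\equiv$ for equality up to an additive constant, \eqref{eq:reduce} gives
\[\Gamma_{P_4}\equiv-\Gamma_{C_3},\qquad\Gamma_{P_3\sqcup K_2}\equiv-2\Gamma_{P_4}\equiv2\Gamma_{C_3},\qquad\Gamma_{3K_2}\equiv-4\Gamma_{P_3\sqcup K_2}\equiv-8\Gamma_{C_3}.\]
So the three-edge graphs together contribute a constant plus $(1+O(n^{-1}))\kappa_H\psi(C_3)^{1/2}Y_{C_3}$.

Next let $S\subseteq H$ have at least four edges, and suppose that $S$ is not a basic core. Lemma~\ref{lem:general} shows that $\Var U_S\lesssim\Lambda_H/D$ in each of the three possible cases.
\begin{itemize}
\item If $S$ is a forest, then $\psi(S)=\eta^{e(S)}n^{-t(S)}$ and $j(S)\ge j(H)$. Hence $\Var U_S\lesssim\eta^4n^{-2j(H)}$.
\item If $S$ has a cycle but is not a core, let $F$ be its $2$-core. Then $e(S)>e(F)$ and $v(S)-v(F)=e(S)-e(F)+t(S)$. Hence $\Var U_S\lesssim\psi(S)n^{t(S)}=\eta^{e(S)-e(F)}\psi(F)$.
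\item If $S=F\sqcup C_\ell$ for a core $F$, then $\Var U_S\lesssim\psi(S)=\eta^\ell\psi(F)$.
\end{itemize}
We conclude that
\begin{equation}\label{eq:linear}
\frac{X_H-\E X_H}{\mu_H}=\sum_{F\text{ basic}}c_F(Y_F-\E Y_F)+R,\qquad\E R^2\lesssim\Lambda_H/D.
\end{equation}
Here $c_{C_3}=(1+O(n^{-1}))\kappa_H\psi(C_3)^{1/2}$, and $c_F=(1+O(n^{-1}))N(H,F)\psi(F)^{1/2}$ for all other $F$. By the third case above, the cores that are not basic account for an $O(1/D)$ fraction of $\Lambda_H$. The variance formula now follows from Lemma~\ref{lem:second} and the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counts}(1)]
We first discard further terms from \eqref{eq:linear}. If $p\le1/2$, let $\mathcal F$ consist of $C_3$ and the connected cores in $H$. A disconnected core $F\sqcup F'\subseteq H$ satisfies $\psi(F\sqcup F')=\psi(F)\psi(F')\lesssim\Lambda_H/\Phi_H$.

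If $p>1/2$, let $\mathcal F$ consist of $C_3$ and the cycles in $H$. Any other core $F\subseteq H$ has a shortest cycle $C$ with $v(C)<v(F)$. Since $q/p<1$, it satisfies $\psi(F)\le\psi(C)/n\lesssim\Lambda_H/D$.

Put $\varepsilon=D^{-1/2}+\Phi_H^{-1/2}$. In both cases, when $\varepsilon$ is small enough, \eqref{eq:linear} and part (2) give coefficients $c_F'$ such that
\begin{equation}\label{eq:approx}
\Big\|\widehat X_H-\sum_{F\in\mathcal F}c'_F(Y_F-\E Y_F)\Big\|_2\lesssim\varepsilon,\qquad\sum_{F\in\mathcal F}(c'_F)^2\aut(F)=1.
\end{equation}

Assume that $D\to\infty$ and $np^{m(H)}\to\infty$. Then $\varepsilon\to0$. Any subsequence has a further subsequence along which $p$ stays on one side of $1/2$ and the $c'_F$ converge. Along it, $n(pq)^{m(F)}\to\infty$ for every $F\in\mathcal F$. Theorem~\ref{thm:main} then gives $\widehat X_H\xrightarrow{d.}\N(0,1)$.

Conversely, normality forces $D\to\infty$ by Lemma~\ref{lem:atom}. Suppose that $np^{m(H)}$ is bounded along a subsequence. We argue as Ruci\'nski \cite{Ru88} does in $\G(n,p)$. Along this subsequence $p\to0$, and necessarily $m(H)>1$. A subgraph $F\subseteq H$ of density $m(H)$ is then a core, because deleting a vertex of degree at most $1$ would raise its density. It satisfies $\psi(F)\gtrsim1$. By part (2) and Lemma~\ref{lem:upper},
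\[\Var X_H\gtrsim\mu_H^2\gtrsim(\E X_H)^2.\]
Since $X_H\ge0$, the variable $\widehat X_H$ is bounded below by a constant. It therefore cannot converge to $\N(0,1)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:trace}]
Let $B$ be the matrix with zero diagonal and entries $n^{-1/2}\chi_{uv}$. We claim that for fixed $\ell\ge1$,
\begin{equation}\label{eq:trace}
\tr B^\ell=\sum_{\substack{3\le r\le\ell\\r\equiv\ell\ (\mathrm{mod}\ 2)}}\binom{\ell}{(\ell-r)/2}Y_{C_r}+R_\ell,\qquad\Var R_\ell\lesssim1/D.
\end{equation}
The binomial coefficient equals $\hat f_r$ for $f(x)=x^\ell$. Also $A_G/\sqrt D=B-pD^{-1/2}I$ on the orthogonal complement of the all-ones vector, and the remaining eigenvalue is deterministic. So \eqref{eq:trace} shows that $\tr f(A_G/\sqrt D)-\sum_{r\ge3}\hat f_rY_{C_r}$ has variance $O(1/D)$. The corollary then follows from Theorem~\ref{thm:main}, since $\aut(C_r)=2r$.

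To prove \eqref{eq:trace}, group the closed walks of length $\ell$ by their pattern of repeated vertices. A pattern is a connected multigraph on $v$ vertices with even degrees and edge multiplicities $k_e$. Expand $\chi_e^{k_e}=a_{k_e}+a_{k_e+1}\chi_e$ for every multiple edge. Each resulting term corresponds to a spanning simple subgraph $S$ containing all single edges. Let $h$ be the number of distinct edges omitted from $S$, and put
\[g=\sum_{e\in S}(k_e-1)+\sum_{e\notin S}(k_e-2)=\ell-e(S)-2h\ge0.\]
The product of the coefficients is at most $(pq)^{-g/2}$ in absolute value. So the term equals $Y_S$ times a coefficient of size at most $D^{-g/2}n^{(v-e(S))/2-h}$.

Suppose that $S$ has $c$ components, of which $t$ are trees. Then $v-e(S)\le t$, and $h\ge c-1$ by connectivity. If $S$ is a forest, Lemma~\ref{lem:general} bounds the variance of the term by $O(D^{-g}n^{2c-2-2h})=O(D^{-g})$. Otherwise $t\le c-1$, and the variance is $O(D^{-g}n^{v-e(S)+t-2h})=O(D^{-g})$. It remains to treat $g=0$.

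When $g=0$, the edges of $S$ are exactly the single edges, and all other edges are double. So $S$ has even degrees. If it is a forest, it is edgeless and the term is constant. Otherwise the variance is $O(1/n)$ unless $v-e(S)=t=h=c-1$. In that case $S$ is a cycle $C_r$ together with $h=(\ell-r)/2$ isolated vertices, the pattern is this cycle with pendant trees of double edges, and the term is $(1+O(n^{-1}))Y_{C_r}$.

Such a walk goes once around the cycle and traces the contour of a plane tree at each cycle vertex. There are $\frac r\ell\binom\ell h$ sequences of $r$ plane trees with $h$ edges in total. There are $\ell$ starting times, and each pattern is obtained $r$ times. Hence there are $\binom\ell h$ such patterns, which proves \eqref{eq:trace}.
\end{proof}

\section{Rates of Convergence}\label{sec:rate}
\begin{proposition}\label{prop:stein}
Fix a finite collection $\mathcal F$ of pairwise nonisomorphic connected cores. Let $\Psi$ be the minimum of $D$ and of all $\lambda(J)$ with $J\subseteq F\in\mathcal F$ and $v(J)\ge1$. If $\sum_Fc_F^2\aut(F)=1$, then
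\[W=\sum_{F\in\mathcal F}c_F(Y_F-\E Y_F)\]
is within Wasserstein distance $O(\Psi^{-1/2})$ of $\N(0,1)$.
\end{proposition}

This implies Theorem~\ref{thm:counts}(3). That statement is trivial unless $\varepsilon$ is small, and in that case we apply the proposition to the sum in \eqref{eq:approx}. Subgraphs $J$ of cycles have $\lambda(J)\gtrsim D$, and if $p\le1/2$ then subgraphs $J$ of $H$ have $\lambda(J)\gtrsim\Phi_H$. Hence $\Psi^{-1/2}\lesssim\varepsilon$.

\begin{proof}
We may assume $\Psi\ge1$, and by complementation that $p\le1/2$. By Stein's method (see \cite[Theorem~3.1]{Ros11}), it suffices to bound $|\E[Wf(W)-f'(W)]|$ for all $f$ such that $|f|,|f'|,|f''|\le2$. We use the notation of \eqref{eq:switch}.

\textbf{Step 1: Integration by parts.}
Fix an oriented edge $e$ in each $F\in\mathcal F$. Put
\[K_{F,\uu}=n^{1-v(F)/2}\sum_\phi\chi_{\phi(F-e)},\]
where $\phi$ ranges over injections that send $e$ to $(a,b)$ and avoid $c,c'$. This does not involve $e_1,\dots,e_4$. Define
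\[K_\uu=\sum_Fc_FK_{F,\uu},\qquad\widetilde W=n^{-3}\sqrt{pq}\sum_\uu(Q_\uu-Q'_\uu)K_\uu,\]
so that $\E\widetilde W=0$.

Let $F_I$ be obtained from $F-e$ by adding the vertices $c,c'$ and the edges $e_i$ for $i\in I$. The monomial $\prod_{i\in I}\chi_i$ in \eqref{eq:switch} contributes $c_Fn^{-1}Y_{F_I}$ to $\widetilde W$, times a coefficient $\pm1$ or $\pm\theta$. For $I=\{1\}$ this is $(1+O(n^{-1}))c_FY_F$. The graph $F-e$ is a path if $F$ is a cycle, and otherwise has no tree component. So for every other $I$ that occurs, either $t(F_I)\le1$ or $F_I$ is a forest with two components. Lemma~\ref{lem:general} gives $\Var Y_{F_I}\lesssim n$ in both cases. Therefore $\|\widetilde W-W\|_2\lesssim D^{-1/2}$.

When $Q_\uu\ne0$, let $W-\delta_\uu$ be the value of $W$ after the switching. The switching bijection gives
\[\E\widetilde Wf(W)=n^{-3}\sqrt{pq}\sum_\uu\E\big[Q_\uu K_\uu\big(f(W)-f(W-\delta_\uu)\big)\big].\]
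Define
\[Z=n^{-3}\sqrt{pq}\sum_\uu Q_\uu K_\uu\delta_\uu,\qquad\mathcal E=n^{-3}\sqrt{pq}\sum_\uu\E\,Q_\uu|K_\uu|\delta_\uu^2.\]
Taylor's theorem gives $\E\widetilde Wf(W)=\E Zf'(W)+O(\mathcal E)$. The same identity with $f(x)=x$, together with Lemma~\ref{lem:second}, gives $\E Z=\E\widetilde WW=1+O(D^{-1/2})$. It now suffices to prove that $\mathcal E\lesssim\Psi^{-1/2}$ and $\Var Z\lesssim\Psi^{-1}$.

\textbf{Step 2: Decomposing the increment.}
Group the injections $\phi$ of each $F'\in\mathcal F$ by the set $R\subseteq V(F')$ that is mapped into $\{a,b,c,c'\}$ and by the restriction of $\phi$ to $R$. Let $\iota$ be the number of edges mapped to $e_1,\dots,e_4$. The switching changes the product of $\chi$ over these edges by a deterministic amount $O(p^{-\iota/2})$. This amount is zero if $\iota\in\{0,4\}$, so we may assume $1\le\iota\le3$. Then $|R|\ge\iota+1$, and hence
\[\omega:=n^{2-|R|}p^{1-\iota}\le1.\]
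Thus, when $Q_\uu\ne0$, the quantity $n\sqrt p\,\delta_\uu$ is a linear combination of $O(1)$ sums
\[L_\uu=n^{1-v(F')/2}p^{(1-\iota)/2}\sum_{\phi\text{ in the group}}\chi_{\phi(F')\setminus\{e_1,\dots,e_4\}},\]
with bounded deterministic coefficients that do not depend on $\uu$. Each $K_{F,\uu}$ is itself a sum of this form, with $|R|=2$ and $\iota=1$.

\textbf{Step 3: The Taylor remainder.}
Expand $\E Q_\uu L_\uu^r$, for $r\in\{2,4\}$, over overlays of $r$ copies of $F'$ that agree on $R$. We have
\begin{equation}\label{eq:Q}
Q_\uu=(1+\alpha\chi_1)(1+\alpha\chi_3)(1-\alpha^{-1}\chi_2)(1-\alpha^{-1}\chi_4).
\end{equation}
Each edge taken from this product is a new single edge, and so costs a factor $O(\alpha n^{-1/2})=O(1)$ in \eqref{eq:multi}. As before, every single vertex lies on at least two single edges, so $s_1\ge s_0$.

We now repeat the count leading to \eqref{eq:moment}, with the vertices of $R$ held fixed and the $\iota$ edges removed. For $r=4$, both $J_3$ and $J_4$ contain these vertices and edges. We obtain
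\[\E Q_\uu L_\uu^2\lesssim\omega\le1,\qquad\E Q_\uu L_\uu^4\lesssim\omega^2\max_{J_3,J_4}\prod_{i=3,4}\Big(\frac{n^{|R|}p^\iota}{\lambda(J_i)}\Big)^{1/2}\le\frac{\omega n^2p}\Psi.\]
By Cauchy--Schwarz, $\E Q_\uu|L_\uu|^3\lesssim(n^2p/\Psi)^{1/2}$. Hence
\[\mathcal E\lesssim(n^2p)^{-1/2}\max_L\E Q_\uu|L_\uu|^3\lesssim\Psi^{-1/2}.\]

\textbf{Step 4: Concentration of $Z$.}
The variable $Z$ is a bounded linear combination of sums $n^{-4}\sum_\uu Q_\uu K_{F,\uu}L_\uu$. Split such a sum according to how the copies of $F$ and $F'$ overlap. Let $\mathcal O$ consist of $a,b,c,c'$ and all vertices common to the two copies. The total number of vertices is then $v(F)+v(F')+6-|R|-|\mathcal O|$.

Expand \eqref{eq:Q}, and use $\chi_e^2=1+\theta\chi_e$ on each doubled edge. Every resulting term has the form
\[O\big(\omega^{1/2}n^{-|\mathcal O|/2}p^{-e(S_0)/2}\big)\,Y_S,\]
with a deterministic coefficient. Here $S$ is the graph of retained edges, on all vertices of the overlay. Its subgraph $S_0$ has vertex set $\mathcal O$ and consists of the retained doubled edges and the retained edges among $e_1,e_3$. Each component of $S_0$ is isomorphic to a subgraph of $F$. By Lemma~\ref{lem:general}, the term has variance
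\begin{equation}\label{eq:varZ}
O\big(n^{t(S)-|\mathcal O|}p^{-e(S_0)}\big).
\end{equation}

A vertex outside $\mathcal O$ keeps all of its edges from $F$ or $F'$, and both of these graphs are connected cores that meet $\mathcal O$. So every component of $S$ meets $\mathcal O$, and every leaf of $S$ lies in $\mathcal O$. In particular $t(S)\le t(S_0)$. Thus \eqref{eq:varZ} is bounded by a product over the components $J$ of $S_0$, with a factor $(np)^{-e(J)}$ if $J$ is a tree and a factor $1/\lambda(J)$ otherwise. Each factor is at most $1$, and is at most $1/\Psi$ if $J$ has an edge.

It remains to consider the case that $S_0$ is edgeless. If $S$ is edgeless too, the term is constant. Otherwise some component of $S$ either is not a tree or has two leaves in $\mathcal O$. Then $t(S)\le|\mathcal O|-1$, and \eqref{eq:varZ} is $O(1/n)$. In all cases the variance is $O(1/\Psi)$, which completes the proof.
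\end{proof}

\end{document}
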